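\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\title[Linear Lipschitz homotopies]{Simply connected spaces with linear Lipschitz homotopies and nullhomotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the simply connected finite complexes $Y$ for which homotopies between $L$-Lipschitz maps into $Y$ can always be chosen $O(L)$-Lipschitz. This question goes back to Gromov and to Ferry and Weinberger, and it has two versions.

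First, nullhomotopies have linear size if and only if the real cohomology of $Y$ embeds in a sum of exterior algebras and the homotopy groups of $Y$ have the same ranks as those of the formal space with the same cohomology. The answer was previously known for formal spaces. We deduce that linear nullhomotopies do not force formality, which settles a question of Berdnikov and Manin (2022).

Second, arbitrary homotopies have linear size if and only if $Y$ is rationally a product of odd-dimensional spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a simply connected finite complex with a piecewise linear metric. We say that $Y$ has \emph{linear homotopies} if, for every finite complex $X$, there is a constant $C=C(X,Y)$ such that any two homotopic $L$-Lipschitz maps $X\to Y$, with $L\ge1$, are joined by a $CL$-Lipschitz map $X\times[0,1]\to Y$. We say that $Y$ has \emph{linear nullhomotopies} if this holds whenever one of the two maps is constant. Both properties depend only on the homotopy type of $Y$.

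Which spaces have these properties? The problem originates with Gromov \cite{Gromov} and with Ferry and Weinberger \cite{FW}, and it is stated in this form in \cite[Section 1.1]{BM}. Bounds of this kind are the homotopical input of quantitative cobordism theory \cite{CDMW}. We recall what is known.

Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} proved that rational products of odd spheres have linear homotopies, and found the first simply connected target without linear nullhomotopies. By the work of Chambers, Manin and Weinberger \cite{CMW}, linear homotopies already fail for $\Sp^4$. Manin \cite{Manin} obtained a polynomial bound for homotopies, and a quadratic bound for nullhomotopies, for every $Y$. Berdnikov \cite{Berdnikov} constructed linear nullhomotopies of maps $\Sp^3\to\Sp^2$.

The strongest results, due to Berdnikov, Guth and Manin, concern \emph{formal} spaces, whose rational homotopy type is determined by their cohomology ring. They involve the condition
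\begin{enumerate}
\item[(E)] the graded algebra $H^*(Y;\R)$ embeds in a finite sum $\bigoplus_i\bigwedge^*\R^{n_i}$.
\end{enumerate}

\begin{theorem}[{\cite[Theorem A]{BM}, \cite[Theorems B and C]{BGM}}]\label{th:formal}
Let $Y$ be a formal, simply connected finite complex.
\begin{enumerate}[label=(\arabic*)]
\item The following are equivalent: $Y$ has linear nullhomotopies; $Y$ satisfies \textup{(E)}; there is an algebra homomorphism sending each class in $H^*(Y;\R)$ to a closed flat form which represents it.
\item For every finite complex $X$, nullhomotopic $L$-Lipschitz maps $X\to Y$ have $O(L(\log L)^C)$-Lipschitz nullhomotopies, where $C=C(Y)$.
\end{enumerate}
\end{theorem}

The proofs use self-maps of $Y$ which multiply $H^k(Y;\R)$ by $p^k$, and only formal spaces have such maps. In the remark following \cite[Theorem A]{BM}, Berdnikov and Manin leave open whether linear nullhomotopies imply formality.

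Our starting point is a construction which Detaille, Grzela and Mazowiecka \cite[Sections 4 and 5]{DGM}, following Rivi\`ere \cite{Riviere}, used to find minimizing $n$-harmonic maps. They show that large multiples of a homotopy class are cheap by composing one fixed representative with an efficient self-map of the target. For projective spaces, they build this self-map one cell at a time from quantitative nullhomotopies. They then reach the exact class by inserting spheres. We run this scheme in every cell of a fine grid, with differential forms in place of maps. In that setting, the efficient maps can be borrowed from a different space.

This space is the formal simply connected finite complex $Y_0$ with the same rational cohomology ring as $Y$. It is unique up to rational equivalence. One always has $\rank\pi_k(Y)\le\rank\pi_k(Y_0)$, and we consider the condition
\begin{enumerate}
\item[(R)] $\rank\pi_k(Y)=\rank\pi_k(Y_0)$ for every $k\ge2$.
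\end{enumerate}
Our main result is the following.

\begin{theorem}\label{th:main}
For a simply connected finite complex $Y$, the following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $Y$ has linear nullhomotopies.
\item For every $n$, nullhomotopic $L$-Lipschitz maps $\Sp^n\to Y$, with $L\ge1$, extend to $C(n,Y)L$-Lipschitz maps $\bB^{n+1}\to Y$.
\item $Y$ satisfies \textup{(E)} and \textup{(R)}.
\end{enumerate}
\end{theorem}

The question of Berdnikov and Manin then has a negative answer.

\begin{corollary}\label{cor:example}
The complex
\[
Y=(\Sp^4_a\vee\Sp^4_b\vee\Sp^3_c\vee\Sp^3_d)\cup_{[a,b]+[c,[c,d]]}e^8
\]
has linear nullhomotopies and is not formal.
\end{corollary}

The two conditions play different roles. Condition (R) alone decides whether nullhomotopies are almost linear.

\begin{proposition}\label{pr:gap}
If \textup{(R)} holds, then for every finite complex $X$ and every $\eps>0$, nullhomotopic $L$-Lipschitz maps $X\to Y$ have $O(L^{1+\eps})$-Lipschitz nullhomotopies. If \textup{(R)} fails, there are $n$ and $\gamma>0$ such that, for arbitrarily large $L$, some nullhomotopic $L$-Lipschitz map $\Sp^n\to Y$ has no $L^{1+\gamma}$-Lipschitz extension to $\bB^{n+1}$.
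\end{proposition}

Finally, a much shorter argument shows that the targets found in \cite{CDMW} are the only ones with linear homotopies.

\begin{theorem}\label{th:homotopies}
A simply connected finite complex has linear homotopies if and only if it is rationally equivalent to a (possibly empty) product of odd-dimensional spheres.
\end{theorem}

The main difficulty is to construct the nullhomotopies in Theorem~\ref{th:main}. After rescaling, the Lie model of $Y$ is a small perturbation of that of $Y_0$, in the spirit of Halperin and Stasheff \cite{HS}. We can therefore use Theorem~\ref{th:formal} across a range of scales. However, this must be repeated an unbounded number of times, and each repetition costs a constant factor. To remove the loss, we confine it to the gaps of a Cantor set of positive measure. We then precompose with a corrugation of the domain, which has bounded Lipschitz constant and contracts strongly over these gaps. Corrugations go back to Nash \cite{Nash}, and a different way of trading space between the bulk of a cell and thin layers appears in \cite{BGM}.

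\subsection{Outline of the paper}
Section~\ref{s:prelim} sets up the algebraic tools. In Section~\ref{s:loss}, we refine forms with an arbitrarily small power loss, for any $Y$. In Section~\ref{s:sharp}, we remove the loss under condition (E). Theorem~\ref{th:main}, Corollary~\ref{cor:example} and Proposition~\ref{pr:gap} are proved in Section~\ref{s:main}, and Theorem~\ref{th:homotopies} in Section~\ref{s:homotopies}. The corrugation is constructed in Appendix~\ref{a:corr}.

\subsection*{Notation}
We write $I=[0,1]$ and $Q=I^k$. Cubical complexes are finite and made of unit cubes. Every finite complex is bi-Lipschitz to one. Constants $C$ may change from line to line and depend on $Y$ and on dimensions, but never on the parameters $t$, $K$ or $L$. We write $a\lesssim b$ for $a\le Cb$. The letter $B$ denotes an integer $B\ge2$.

\section{Preliminaries}\label{s:prelim}

\subsection{Lie models and weights}
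We refer to \cite[Sections 22--24]{FHT} for the following facts. Let $V=\bigoplus_{k\ge2}V_k$, where $V_k=H_k(Y;\R)$ is placed in degree $k-1$. Let $\LL$ be the free graded Lie algebra on $V$, viewed inside the tensor algebra. We denote by $\LL_j$ its part of degree $j$, and by $\LL_j^r$ the span of the brackets of length $r$ in $\LL_j$. These spaces are finite-dimensional, and $1\le r\le j$.

The minimal Lie model of $Y$ is given by a differential $\partial=\partial_1+\partial_2+\dotsb$ on $\LL$, defined over $\Q$, where $\partial_i$ lowers degree by $1$ and raises length by $i$. The part $\partial_1$ is dual to the cup product, and $(\LL,\partial_1)$ is the model of $Y_0$. Conversely, every such rational differential is the model of a simply connected finite complex.

For $t\in[0,1]$, we set $\partial^t=\sum_i t^{i-1}\partial_i$. Let $\delta_\lambda$ be the Lie algebra automorphism which multiplies $\LL^r_j$ by $\lambda^{j+r}$. Then
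\[
\delta_\lambda\partial^t=\partial^{\lambda t}\delta_\lambda .
\]
Hence the rank of $\partial^t$ on $\LL_j$ is the same for all $t>0$, and it can only drop at $t=0$. Since $H_{k-1}(\LL,\partial^1)\cong\pi_k(Y)\otimes\R$ and $H_{k-1}(\LL,\partial^0)\cong\pi_k(Y_0)\otimes\R$,
\begin{equation}\label{eq:R}
\text{(R)}\iff\text{for each $j$, the rank of $\partial^t$ on $\LL_j$ is constant for $t\in[0,1]$.}
\end{equation}

\subsection{Connections}
For a compact polyhedron $P$, let $\Omega^*(P)$ be the algebra of Whitney's flat forms, that is, bounded forms with bounded differential; see \cite{Whitney} and \cite[Section 2]{BM}. They compute real cohomology, pull back under Lipschitz maps, and can be glued along subpolyhedra. Their product is continuous for bounded weak convergence. Every exact form $\beta$ has a primitive of supremum norm at most $C(P)\|\beta\|_\infty$.

We use the formalism of Chen \cite{Chen}. Put $D_t=\dd+\partial^t$, with the Koszul sign rule. A \emph{$t$-connection} on $P$ is an element
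\[
\omega\in\bigoplus_j\Omega^{j+1}(P)\otimes\LL_j\qquad\text{such that}\qquad D_t\omega+\omega^2=0 .
\]
Equivalently, it is a morphism from the cochain algebra of $(\LL,\partial^t)$ to $\Omega^*(P)$. We write $\omega^{[r]}$ for its component of length $r$. A $0$-connection is \emph{linear} if $\omega=\omega^{[1]}$. Linear connections correspond to algebra homomorphisms from $H^*(Y;\R)$ to closed forms.

A \emph{gauge} is an element $g=e^\xi$ with $\xi\in\bigoplus_j\Omega^j(P)\otimes\LL_j$. Gauges act from the right on $t$-connections by
\begin{equation}\label{eq:gauge}
\omega^g=g^{-1}\omega g+\mu_t(g),\qquad \mu_t(g)=g^{-1}D_tg .
\end{equation}
If $\omega=\mu_t(g)$, we call $g$ a \emph{potential} of $\omega$. In that case,
\begin{equation}\label{eq:Dxi}
D_t\xi=\frac{\ad\xi}{1-e^{-\ad\xi}}\,\omega=\omega+\tfrac12[\xi,\omega]+\dotsb .
\end{equation}
The coefficients of $\xi$ are forms of positive degree, so all these series are finite.

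We fix bases of the spaces $\LL_j^r$. Let $\|\omega\|$ be the largest supremum norm of a coefficient of $\omega$, and let $|g|=\|\xi\|+\|\dd\xi\|$. The operations above obey polynomial bounds in these norms, uniformly in $t$. In particular,
\begin{equation}\label{eq:perturb}
\|\mu_t(g)-\mu_0(g)\|\le t\,(2+|g|)^C .
\end{equation}
A gauge on a subcomplex of a cubical complex extends to the whole complex, with $|g|$ multiplied by a dimensional constant. Indeed, one extends $\xi$ cube by cube, using a radial projection and a cutoff.

A \emph{homotopy} is a $t$-connection on $P\times I$. Acting with $e^{s\xi}$, $s\in I$, gives a homotopy from $\omega$ to $\omega^g$, which is constant on any subcomplex where $g=1$.

We will change scales in two ways. Let $\lambda P$ denote $P$ with its metric multiplied by $\lambda$, subdivided into unit cubes when $\lambda$ is an integer. \emph{Stretching} by $\lambda$ means viewing the same forms on $\lambda P$. It divides the norm of an $m$-form by $\lambda^m$. The \emph{zoom} $Z_K$ is $\delta_K$ followed by stretching by $K$. It turns $t$-connections into $Kt$-connections, and
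\begin{equation}\label{eq:Knorm}
\|\omega\|_K\coloneqq\|Z_K\omega\|=\max_r K^{r-1}\|\omega^{[r]}\| .
\end{equation}
Thus $\|\omega\|_K\le B$ means that the $m$-form coefficients of $\delta_K\omega$ are bounded by $BK^m$. On gauges, $Z_K$ multiplies $\|\xi^{[r]}\|$ by $K^r$ and $\|\dd\xi^{[r]}\|$ by $K^{r-1}$. In particular, no norm increases when $K\le1$. For a $t$-connection with $t>0$, we put
\[
\|\omega\|_*=\|\omega\|_{1/t}.
\]
This quantity is invariant under zooms.

\subsection{Tools for constructing gauges}
In the next three lemmas, constants may depend on the polyhedron.

\begin{lemma}\label{le:poincare}
Let $P$ be contractible, and let $\omega,\omega'$ be $t$-connections of norm at most $B$. Then $\omega'=\omega^h$ with $|h|\le B^C\|\omega-\omega'\|$. In particular, $\omega$ has a potential $a$ with $|a|\le B^C$.
\end{lemma}

\begin{proof}
If $\omega$ and $\omega'$ agree in lengths less than $r$, their equations show that $(\omega'-\omega)^{[r]}$ is closed. Write it as $\dd\xi$ with $\|\xi\|\lesssim\|\omega-\omega'\|$. Acting on $\omega$ with $e^\xi$ gives agreement in lengths up to $r$, and changes $\omega$ by at most $B^C\|\omega-\omega'\|$. We conclude by induction on $r$.
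\end{proof}

We denote by $v$ the volume form of total mass $1$ on a sphere.

\begin{lemma}\label{le:class}
Let $k\ge2$.
\begin{enumerate}[label=(\arabic*)]
\item A $t$-connection $\omega$ on $\Sp^k$ with $\|\omega\|\le B$ is gauge equivalent to $v\otimes z$, for a cycle $z$ with $|z|\le B^C$. The class $[\omega]\coloneqq[z]\in H_{k-1}(\LL,\partial^t)$ is well defined, and it vanishes if and only if $\omega$ has a potential.
\item Let $P$ have dimension at most $k+1$ and reduced real cohomology only in degree $k$. For a $t$-connection $\omega$ on $P$ and a Lipschitz map $u\colon\Sp^k\to P$, the class $[u^*\omega]$ is a linear function of $u_*[\Sp^k]\in H_k(P;\R)$.
\item If $v\otimes z$ extends to a $t$-connection $\Theta$ on $\bB^{k+1}$ with $\|\Theta\|\le B$, then $z=\pm\partial^tw$ for some $w\in\LL_k$ with $|w|\le B^C$ and $w^{[1]}=\int_{\bB^{k+1}}\Theta^{[1]}$.
\end{enumerate}
\end{lemma}

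\begin{proof}
Let $P$ be as in (2), and let the forms $v_i$ represent a basis of $H^k(P;\R)$. Their products vanish, since $2k>k+1$. Suppose that the part of $\omega$ of length less than $r$ is $\sum v_i\otimes z_i$. In length $r$, the equation reads
\[
\dd\omega^{[r]}\pm\sum v_i\otimes(\partial^tz_i)^{[r]}=0 .
\]
Passing to cohomology shows that both terms vanish. A gauge of length $r$ then removes the exact part of $\omega^{[r]}$. By induction, $\omega$ is gauge equivalent to $\sum v_i\otimes z_i$, where the $z_i$ are polynomially bounded cycles.

If $\omega$ and $\omega'=\omega^{e^\xi}$ are connections on $\Sp^k$ whose coefficients have top degree, then $\omega'-\omega=D_t\xi$ by \eqref{eq:gauge} and \eqref{eq:Dxi}. Hence
\begin{equation}\label{eq:stokes}
\int\omega'-\int\omega=\pm\partial^t\int\xi .
\end{equation}
This shows that $[\omega]$ is well defined, and that in (2) we have $[u^*\omega]=\sum(\int u^*v_i)[z_i]$. If $z=\partial^tw$, then $e^{\pm v\otimes w}$ is a potential of $v\otimes z$. For (3), take the potential $e^\xi$ of $\Theta$ given by Lemma~\ref{le:poincare} and put $w=\int_{\Sp^k}\xi$. The claim follows from \eqref{eq:stokes} and $\dd\xi^{[1]}=\Theta^{[1]}$.
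\end{proof}

Given connections on a cube $Q$ and on $\Sp^k$, we can \emph{insert} the second into the first by pulling back along a fixed pinch map $Q\to Q\vee\Sp^k$ which is the identity on $\partial Q$. By (2), classes add under this operation.

\begin{lemma}\label{le:potential}
Assume that $t\in\{0,1\}$, or that \textup{(R)} holds. If a $t$-connection $\omega$ on $P$ with $\|\omega\|\le B$ has a potential, then it has one with $|g|\le B^C$.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded by $B^C$. By \eqref{eq:R}, the nonzero singular values of $\partial^t$ on each $\LL_j$ are bounded below, uniformly over the allowed values of $t$.

Let $g=e^\xi$ be a potential, and denote by $\xi_j$ the component with values in $\LL_j$. Suppose that $\xi_i$ and $\dd\xi_i$ are bounded for $i<j$. By \eqref{eq:Dxi}, the forms $\dd\xi_{j-1}\pm\partial^t\xi_j$ and $\dd\xi_j\pm\partial^t\xi_{j+1}$ are bounded. Split $\LL_j$ orthogonally into the boundaries, their complement in the cycles, and the complement of the cycles. The third component of $\xi_j$ is bounded, together with its differential. The second has bounded differential, so it is the sum of a bounded form and a closed one.

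Let $\beta_i\otimes z_i$ be finitely many products of a closed $j$-form and a cycle, whose classes span $H^j(P;\R)\otimes H_j(\LL,\partial^t)$. We have shown that
\begin{equation}\label{eq:split}
\xi_j=\xi_j'+\sum_i\lambda_i\,\beta_i\otimes z_i+(D_t\theta)_j ,
\end{equation}
where $\xi'_j$ and $\dd\xi_j'$ are bounded, $\lambda_i\in\R$, and $\theta$ is the sum of a $(j-1)$-form with values in the cycles of $\LL_j$ and a $j$-form with values in $\LL_{j+1}$. The element $\zeta=\sum\lambda_i\beta_i\otimes z_i+D_t\theta$ satisfies $D_t\zeta=0$ and $\zeta_i=0$ for $i<j$. Thus $e^{-\zeta}g$ is again a potential of $\omega$. Its logarithm has the same components as $\xi$ below degree $j$, and the component $\xi_j'$ in degree $j$. We conclude by induction on $j$.
\end{proof}

\subsection{From connections to maps}
The quasi-isomorphism which defines the Lie model is a $1$-connection $\eta$ on $Y$. The assignment $u\mapsto[u^*\eta]$ induces the isomorphism
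\begin{equation}\label{eq:pi}
\pi_k(Y)\otimes\R\cong H_{k-1}(\LL,\partial^1),
\end{equation}
under which the Hurewicz map is the projection to length one \cite[Theorem 15.11 and Section 24]{FHT}. Likewise, we have a $0$-connection $\eta_0$ on $Y_0$. \emph{When \textup{(E)} holds, we choose $\eta_0$ linear}, which is possible by Theorem~\ref{th:formal}(1). Observe that
\begin{equation}\label{eq:pullback}
\|\delta_tf^*\eta\|_*\lesssim1\qquad\text{if $f$ is $L$-Lipschitz and $t=1/L$.}
\end{equation}

The converse is Manin's shadowing principle \cite{Manin}, which builds on an argument of Guth. We include a proof in the present language.

\begin{lemma}[Shadowing]\label{le:shadow}
Let $(P,A)$ be a cubical pair of dimension at most $n$, and let $\Lambda\ge1$ be an integer. Let $f\colon P\to Y$ be Lipschitz, and $\Lambda$-Lipschitz on $A$. Let $\omega$ be a $1$-connection which is homotopic to $f^*\eta$ relative to $A$, and whose $m$-form coefficients are bounded by $\Lambda^m$.

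Then $f$ is homotopic relative to $A$ to a $C\Lambda$-Lipschitz map $f'$. Moreover, $\omega$ is joined to $f'^*\eta$ by a connection on $P\times[0,1/\Lambda]$ whose $m$-form coefficients are bounded by $C\Lambda^m$. Here $C=C(n,Y)$. The same holds for $Y_0$, $\eta_0$ and $0$-connections.
\end{lemma}

\begin{proof}
After stretching, we may assume that $\Lambda=1$. Let $\Theta$ be the given homotopy. We deform the pair $(f,\Theta)$, keeping $\omega$ fixed, so that it becomes bounded on successive skeleta. Let $\sigma\not\subset A$ be a $k$-cube, $k\ge1$, over whose boundary the pair is bounded.

The map $f|_{\partial\sigma}$ has a filling $f_1$ with bounded Lipschitz constant. This follows from the Arzel\`a--Ascoli theorem, since uniformly close maps are joined by a short Lipschitz homotopy. The connections $\omega$, $\Theta|_{\partial\sigma\times I}$ and $f_1^*\eta$ form a bounded connection on $\partial(\sigma\times I)$. With $f$ in place of $f_1$, its class would be zero. By Lemma~\ref{le:class}, the sphere formed by $f_1$ and $f|_\sigma$ has bounded image in $\pi_k(Y)\otimes\R$. Its class therefore lies in a fixed finite set; for $k=1$ it is trivial. Hence there is a homotopy $F$, relative to $\partial\sigma$, from $f|_\sigma$ to a map $f'$ with bounded Lipschitz constant.

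The connection on $\partial(\sigma\times I)$ formed with $f'$ is bounded and has class zero. Extending a bounded potential given by Lemma~\ref{le:potential}, we get a bounded filling $\Theta'$. Now $\Theta$, $\Theta'$, $F^*\eta$ and constant homotopies form a connection on $\partial(\sigma\times I\times I)$. By \eqref{eq:pi}, inserting an element of $\pi_{k+1}(Y)$ into $F$ makes its class bounded. Inserting a bounded connection $v\otimes z$ into $\Theta'$ then makes the class zero. The connection now extends over $\sigma\times I\times I$, which is the required deformation over $\sigma$.

To extend the deformation over a higher cube $\sigma'$, we first extend $F$ by retracting $\sigma'\times I$ onto the union of all its facets but one. We then extend the connection over $\sigma'\times I\times I$ in the same way.
\end{proof}

\section{Refinement with a small loss}\label{s:loss}

In view of Lemma~\ref{le:shadow}, our task is to turn a bound on $\|\omega\|$ into a bound on $\|\omega^g\|_*$. We first obtain a bound on $\|\omega^g\|_K$ when $K$ is a small power of $1/t$.

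\begin{proposition}\label{pr:step}
Let $(P,A)$ be a cubical pair of dimension at most $n$, let $K\ge4$ be an integer, and let $0\le t\le K^{-n}$. Set $E=1$ if \textup{(E)} holds, and $E=\log K$ otherwise. If $\omega$ is a $t$-connection with $\|\omega\|\le B$ and $\|\omega|_A\|_K\le B$, then there is a gauge $g$, equal to $1$ on $A$, such that
\[
|g|+\|\omega^g\|_K\le(BE)^C,\qquad C=C(n,Y).
\]
If \textup{(E)} holds and $(P,A)=(Q,\partial Q)$, we may also require that $\|\omega^g-\rho\|\le B^Ct$ on $Q^-=[1/K,1-1/K]^k$, for a linear connection $\rho$ on $Q^-$ with $\|\rho\|\le B^C$.
\end{proposition}

\begin{proof}
We call a quantity \emph{controlled} if it is at most $(BE)^C$. It suffices to treat $(Q,\partial Q)$ in each dimension $k\le n$. Indeed, suppose that $\|\omega\|_K$ is controlled on the $(k-1)$-skeleton. We apply the case of a cube to each $k$-cube outside $A$, glue the resulting gauges, and extend them to $P$, with value $1$ on $A$. Then $\|\omega\|$ remains controlled on $P$, and $\|\omega\|_K$ is controlled on the $k$-skeleton.

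Connections vanish in dimension at most $1$. So let $k\ge2$, and assume the proposition in dimension $k-1$.

\textsc{Step 1. Cheap representatives.}
We claim that every controlled class in $H_{k-1}(\LL,\partial^0)$ is represented by a $0$-connection on $\Sp^k$ with controlled $\|\cdot\|_K$, which is linear if (E) holds.

We first represent a fixed finite spanning set. If (E) holds, we use the linear connections $u^*\eta_0$, where $u$ runs over generators of $\pi_k(Y_0)$.

In general, the homology of $\partial^0$ is graded by length. A cycle $z$ of length one is represented by $v\otimes z$. The part of length at least two is spanned by maps $u\colon\Sp^k\to Y_0$ with trivial integral Hurewicz image. By the relative Hurewicz theorem, we may take $u$ with values in the $(k-1)$-skeleton of $Y_0$. On this skeleton, the induction hypothesis gives a gauge $g$ such that $\|\eta_0^g\|_K$ is controlled. Then $u^*(\eta_0^g)$ represents the class of $u$. Here $\eta_0^g$ plays the role of the efficient self-map in \cite[Section 5]{DGM}.

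We can add and negate representatives by pinch maps and reflections, and we can apply $\delta_\lambda$ at a cost polynomial in $\lambda$. By the Vandermonde determinant, each homogeneous component of a class $z$ has a nonzero multiple which is an integer combination of $\delta_1z,\dotsc,\delta_kz$. We can thus represent a homogeneous basis. Applying $\delta_\lambda$ and reflections gives the controlled real multiples of its elements, and adding these proves the claim.

\textsc{Step 2. The case $t=0$.}
The connection $\delta_K\omega|_{\partial Q}$ extends to $Q$, so it is homotopic to zero. Apply Lemma~\ref{le:shadow} to it, with target $Y_0$ and $\Lambda=BK$. We obtain a nullhomotopic $CBK$-Lipschitz map $u\colon\partial Q\to Y_0$, and a homotopy from $\delta_K\omega|_{\partial Q}$ to $u^*\eta_0$. We place this homotopy on the shell between $\partial Q$ and $\partial Q^-$, whose width $1/K$ is at least $1/\Lambda$.

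By Theorem~\ref{th:formal}, $u$ extends to a $K(BE)^C$-Lipschitz map $U$ on $Q^-$. We fill $Q^-$ with $U^*\eta_0$ and apply $\delta_{1/K}$. The result is a $0$-connection $\omega'$ on $Q$, equal to $\omega$ on $\partial Q$, with $\|\omega'\|_K$ controlled.

Together, $\omega$ and $\omega'$ form a connection on the double of $Q$, and its class is controlled by Lemma~\ref{le:class}. By Step 1, we can cancel this class by an insertion in $Q^-$, keeping $\|\omega'\|_K$ controlled. Under (E), the connection $\omega'$ is linear on $Q^-$. Lemma~\ref{le:potential} gives a controlled potential on the double. If $a$ and $a'$ are its restrictions to the two halves, then $g=a^{-1}a'$ equals $1$ on $\partial Q$, and $\omega^g=\omega'$.

\textsc{Step 3. The case $t>0$.}
Write $\omega=\mu_t(a)$ with $|a|\le B^C$. By \eqref{eq:perturb} and $tK^n\le1$, the $0$-connection $\mu_0(a)$ satisfies the hypotheses with $B^C$ in place of $B$. Let $g$ be the gauge given for it by Step 2. By \eqref{eq:perturb} again, $\omega^g=\mu_t(ag)$ differs from $\mu_0(ag)$ by at most $(BE)^Ct$. Both conclusions follow, with $\rho=\mu_0(ag)|_{Q^-}$.
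\end{proof}

\begin{proposition}\label{pr:loss}
Let $(P,A)$ be a cubical pair of dimension at most $n$, let $0<t\le1$, and let $\eps>0$. If $\omega$ is a $t$-connection with $\|\omega\|\le B$ and $\|\omega|_A\|_*\le B$, then there is a gauge $g$, equal to $1$ on $A$, such that
\[
|g|+\|\omega^g\|_*\le C_\eps B^Ct^{-\eps}.
\]
The constants do not depend on $(P,A)$, and $C$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
Stretching by $B$, we get a $t_0$-connection $\omega_0$, with $t_0=t$, which satisfies
\begin{equation}\label{eq:state}
\|\omega_i\|\le1,\qquad\|\omega_i|_A\|_*\le1
\end{equation}
for $i=0$. Given a $t_i$-connection $\omega_i$ satisfying \eqref{eq:state}, put $K_i=\lfloor t_i^{-1/n}\rfloor$. As long as $K_i$ exceeds a constant depending on $\eps$, Proposition~\ref{pr:step} gives a gauge $g_i$, equal to $1$ on $A$, and an integer $N_i\le K_i^\eps$ such that $|g_i|+\|\omega_i^{g_i}\|_{K_i}\le N_i$. Let $\omega_{i+1}$ be $Z_{K_i}(\omega_i^{g_i})$ stretched by $N_i$. It satisfies \eqref{eq:state}, with $t_{i+1}=K_it_i$.

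The process stops after at most $\log_2(1/t)$ steps. At that point $t_i\ge1/C_\eps$, and so $\|\omega_i\|_*\le C_\eps$. The total stretching factor is $\lambda=B\prod N_i\le Bt^{-\eps}$. Undoing the stretchings multiplies norms by at most $\lambda^n$. Undoing the zooms preserves $\|\cdot\|_*$ and does not increase the norms of gauges. Hence the product $g$ of the $g_i$, transported back to $P$, satisfies $|g|+\|\omega^g\|_*\le C_\eps(Bt^{-\eps})^C$. It remains to rename $\eps$.
\end{proof}

\section{Refinement without loss}\label{s:sharp}

The following theorem is the core of the paper.

\begin{theorem}\label{th:sharp}
Assume \textup{(E)}. Under the hypotheses of Proposition~\ref{pr:loss}, there is a gauge $g$, equal to $1$ on $A$, such that
\[
|g|+\|\omega^g\|_*\le C(n,Y,B).
\]
\end{theorem}

Its geometric ingredient is proved in Appendix~\ref{a:corr}.

\begin{lemma}\label{le:corr}
For $k\ge2$, there is $c>0$ with the following property. Let $R$ be large, and let $S\subset\R$ be a finite set whose points are at least $R$ apart. Then there is a $(1+R^{-c})$-Lipschitz map $\psi\colon\R^k\to\R^k$ such that $|\psi(x)-x|\le R$ for all $x$, and such that $\psi$ is $R^{-c}$-Lipschitz near $x$ whenever some coordinate of $\psi(x)$ is within distance $2$ of $S$.
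\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
As in Proposition~\ref{pr:step}, it suffices to treat $(Q,\partial Q)$ with $k\ge2$. In this proof, constants may depend on $B$. We put $\tau=1/(4k)$ and fix a small constant $t_*>0$. If $t>t_*$, we take $g=1$. We therefore assume that $t\le t_*$. An estimate holds \emph{at scale $\ell$} if it holds after applying $Z_{1/\ell}$.

\textsc{Step 1. A linear connection in the bulk.}
Set $t_{-1}=t$, $m_{-1}=\lfloor t^{-\tau}\rfloor$ and $w_{-1}=1/m_{-1}$. We apply Proposition~\ref{pr:step} with $K=m_{-1}$. We may then assume that $\|\omega\|\lesssim1$ at scale $w_{-1}$, and that
\[
\|\omega-\rho\|\lesssim t\qquad\text{on }q_0=[w_{-1},1-w_{-1}]^k,
\]
where $\rho$ is linear and $\|\rho\|\lesssim1$. By \eqref{eq:Knorm}, $\rho$ has the same norm at every scale. We keep this $\rho$ throughout the proof.

\textsc{Step 2. Nested cubes and walls.}
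The only interval of generation $0$ is $[w_{-1},1-w_{-1}]$. Suppose that the intervals of generation $i$ have length $\ell_i$, and put $t_i=t/\ell_i$. If $t_i>t_*$, this generation is \emph{terminal} and we stop. Otherwise, we set
\[
m_i=\lfloor t_i^{-\tau}\rfloor,\qquad w_i=\ell_i/m_i^2 .
\]
We cut each interval into $m_i$ equal parts, and let $S_i$ be the set of the endpoints of all these parts. Deleting a piece of length $w_i$ at both ends of each part gives the intervals of generation $i+1$, of length $\ell_{i+1}=(m_i-2)w_i$. We also put $S_{-1}=\{0,1\}$.

We have $t\le t_0\le2t$, and $m_it_i\le t_{i+1}\le2m_it_i$ for $i\ge0$. If $t_*$ is small, it follows that $m_i^{3/2}\ge2m_{i-1}$. Since $\ell_i\le m_{i-1}w_{i-1}$, we get
\begin{equation}\label{eq:scales}
m_i^{1/2}w_i\le\tfrac12w_{i-1}\qquad(i\ge0).
\end{equation}
Distinct intervals of generation $i$ are at least $2w_{i-1}$ apart. Hence, for every nonterminal $i\ge-1$, the points of $S_i$ are at least $m_i^{1/2}w_i$ apart.

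A cube of generation $i$ is a product of $k$ intervals of generation $i$. We regard $Q$ as a cube of generation $-1$, with the single child $q_0$. The \emph{wall} $W_q$ of a nonterminal cube $q$ of generation $i$ is the closure of $q$ minus its children. At scale $w_i$, it is a cubical complex. Its boundary is the disjoint union of $\partial q$ and the boundaries of the children. Every point of $W_q$ has a coordinate within distance $w_i$ of $S_i$.

\textsc{Step 3. Confining the loss to the walls.}
Put $\omega_Q=\omega$ and $\omega_{q_0}=\omega|_{q_0}$. For a cube $q$ of generation $i\ge1$, we work at scale $\ell_i$. We write $\rho|_q=\mu_0(b)$ with $|b|\lesssim1$, and define $\omega_q=\mu_{t_i}(b)$. At the original scale, $\omega_q$ is a $t$-connection on $q$. By \eqref{eq:perturb}, for every generation $i\ge0$,
\begin{equation}\label{eq:close}
\|\omega_q-\rho\|\lesssim t_i\qquad\text{at scale }\ell_i .
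\end{equation}
The constant does not depend on $i$, because each $\omega_q$ is built directly from $\rho$. In particular, $\|\omega_q\|_*\lesssim1$ if $q$ is terminal.

Let $q'$ be a child of a cube $q$ of generation $i\ge0$. By \eqref{eq:close}, we have $\|\omega_q-\omega_{q'}\|\lesssim m_i^kt_i$ on $q'$ at scale $\ell_{i+1}$. Lemma~\ref{le:poincare} gives a gauge $h_{q'}$ on $q'$ with $\omega_{q'}=\omega_q^{h_{q'}}$ and $|h_{q'}|\lesssim m_i^kt_i$ at that scale. Since $m_i^{2k}t_i\le1$, zooming further gives
\begin{equation}\label{eq:wallscale}
\|\omega_q\|+|h_{q'}|\lesssim1\qquad\text{at scale }w_i .
\end{equation}
This also holds for $i=-1$, with $h_{q_0}=1$.

Fix $\eps>0$. We now apply Proposition~\ref{pr:loss} twice, with an exponent $\eps'$ which is small compared to $\eps$. Note that at scale $w_i$ the parameter of our connections is $t/w_i\in[t_i,1]$.

First, we treat the boundaries of the cubes, independently of one another. If $q=Q$ or if $q$ is terminal, put $\kappa_q=1$. Otherwise, we apply the proposition to $\omega_q|_{\partial q}$ at scale $w_i$, with $A=\emptyset$. In all cases, we get a gauge $\kappa_q$ on $\partial q$ such that
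\[
\|(\omega_q|_{\partial q})^{\kappa_q}\|_*\le C_{\eps'}t_i^{-\eps'} .
\]
Moreover, $|\kappa_q|\le C_{\eps'}t_i^{-\eps'}$ at scale $w_i$, and hence at all larger scales.

Second, we treat the walls. On $\partial W_q$, consider the gauge which equals $\kappa_q$ on $\partial q$, and $h_{q'}\kappa_{q'}$ on the boundary of each child $q'$. It turns $\omega_q$ into $\omega_q^{\kappa_q}$ and $\omega_{q'}^{\kappa_{q'}}$, respectively. We extend it to $W_q$ at scale $w_i$, and then apply the proposition relative to $\partial W_q$. By \eqref{eq:wallscale}, we obtain a gauge $g_q$ on $W_q$, with the same boundary values, such that
\begin{equation}\label{eq:wall}
|g_q|+\|\omega_q^{g_q}\|_*\le C_\eps t_i^{-\eps}\qquad\text{at scale }w_i .
\end{equation}

Let $a_Q$ be a bounded potential of $\omega$, and define $a_{q'}=a_qh_{q'}$ inductively. Then $a_q$ is a potential of $\omega_q$. We define a gauge $a'$ on $Q$ by
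\[
a'=a_qg_q\quad\text{on each wall }W_q,\qquad a'=a_q\quad\text{on each terminal cube }q .
\]
On $\partial q'$, both definitions give $a_{q'}\kappa_{q'}$, and on $\partial Q$ we have $a'=a_Q$. At the original scale, $\|\log h_{q'}\|\lesssim w_i$ and $\|\log g_q\|\le C_\eps w_it_i^{-\eps}$. Since $\sum w_i\lesssim1$ and $w_i\lesssim t_i^\tau$, we have $\|\log a'\|\le C_\eps$ provided that $\eps\le\tau$.

The connection $\omega'=\mu_t(a')$ satisfies $\|\omega'\|_*\lesssim1$ on $\partial Q$ and on the terminal cubes. On the walls of generation $i$, it satisfies $\|\omega'\|_*\le C_\eps t_i^{-\eps}$.

\textsc{Step 4. Removing the loss.}
For each nonterminal generation $i\ge-1$, let $\psi_i$ be the map of Lemma~\ref{le:corr} for $R=m_i^{1/2}$ and the set $S_i/w_i$, conjugated by the dilation of ratio $w_i$. We compose these maps, applying the coarsest first:
\[
\Phi=\dotsb\circ\psi_1\circ\psi_0\circ\psi_{-1}.
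\]
The numbers $t_i\le t_*$ grow at least geometrically for $i\ge0$. Hence $\prod(1+m_i^{-c/2})\lesssim1$, and $\Phi$ has bounded Lipschitz constant.

By \eqref{eq:scales}, the maps applied after $\psi_i$ move points by at most $w_i$ in total, and $\Phi$ moves points by at most $1$. Suppose that $\Phi(x)$ lies in a wall of generation $i$. Then $\psi_i\circ\dotsb\circ\psi_{-1}(x)$ has a coordinate within distance $2w_i$ of $S_i$. Therefore, near $x$, the Lipschitz constant of $\Phi$ is at most
\begin{equation}\label{eq:gain}
Cm_i^{-c/2}\lesssim t_i^{c\tau/2}.
\end{equation}
We now fix $\eps=\min(\tau,c\tau/2)$.

It remains to restore the boundary values. Let $\chi$ be a fixed Lipschitz cutoff, equal to $1$ on $[-2,3]^k$ and to $0$ outside $(-3,4)^k$, and put $\Psi=\mathrm{id}+\chi(\Phi-\mathrm{id})$. Then $\Psi=\Phi$ near $\Psi^{-1}(Q)$. Let $J\colon Q\to[-3,4]^k$ be the dilation about the center of $Q$, and let $\pi\colon\R^k\to Q$ be the radial retraction. The map $F=\pi\circ\Psi\circ J$ has bounded Lipschitz constant and is the identity on $\partial Q$.

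We claim that $\|F^*\omega'\|_*\lesssim1$, and we check this near each $x\in Q$. Put $y=\Psi(J(x))$. If $y\notin Q$, then $F$ takes values in $\partial Q$ near $x$, and the bound holds. It also holds if $y$ is interior to a terminal cube. Otherwise, let $i$ be the lowest generation of a wall containing $y$. Near $y$, we have $\|\omega'\|_*\lesssim t_i^{-\eps}$. All coefficients of $\omega'$ have positive degree, so \eqref{eq:gain} compensates for this factor. This proves the claim.

The gauge $g=a_Q^{-1}F^*a'$ equals $1$ on $\partial Q$, and $\omega^g=F^*\omega'$. We have $\|\log g\|\lesssim1$ by Step 3. Finally, the identity $D_tg=g\,\omega^g-\omega g$ bounds $\dd g$, and so $|g|\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:main}

It is clear that (1) implies (2). We prove the other two implications together with Proposition~\ref{pr:gap}. Throughout the section, $L$ is a positive integer and $t=1/L$.

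\subsection{Sufficiency of the conditions}
Assume (R), and let $f\colon X\to Y$ be nullhomotopic and $L$-Lipschitz. Constants may now depend on $X$. By \eqref{eq:pullback}, the $t$-connection $\omega=\delta_tf^*\eta$ satisfies $\|\omega\|_*\lesssim1$.

\textsc{Step 1. Potentials which come from maps.}
We call a potential $g$ of $\omega$ \emph{geometric} if there are a Lipschitz homotopy $F$ from $f$ to the base point, and a potential $a$ of $\delta_tF^*\eta$, such that $a=g$ on $X\times\{0\}$ and $a=1$ on $X\times\{1\}$. Geometric potentials exist, by Lemma~\ref{le:poincare} applied to the cone over $X$.

Let $\Gamma$ be the set of geometric potentials for the constant map. If $b\in\Gamma$ and $g$ is geometric for $f$, then so is $bg$. Indeed, $D_tb=0$, so we can concatenate the two homotopies and use the potential $ba$ on the first. The set $\Gamma$ contains every gauge $e^{D_t\theta}$, as the potential $e^{D_t((1-s)\theta)}$ on $X\times I$ shows.

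We need further elements of $\Gamma$. By a theorem of Serre \cite{Serre}, an integral class of degree $d$ on a finite complex whose square vanishes has a nonzero multiple which is pulled back from $\Sp^d$. Given $x\in H^j(X;\Z)$ with $j\ge1$, we apply this to the suspension of $x$. We obtain a Lipschitz map $p\colon X\times I\to\Sp^{j+1}$, equal to the base point near both ends.

Let $\alpha\colon\Sp^{j+1}\to Y$ be a based Lipschitz map, and write $\alpha^*\eta=(v\otimes z)^h$. Then $p^*h=1$ at both ends. By Lemma~\ref{le:poincare}, applied on the cone to the free Lie algebra on one generator, $p^*v\otimes z$ has a potential $\exp(\tilde\beta\otimes z+\tilde\beta'\otimes[z,z])$ which equals $1$ on $X\times\{1\}$. Since $\dd\tilde\beta=p^*v$, the restriction $\beta$ of $\tilde\beta$ to $X\times\{0\}$ is closed and represents a nonzero multiple of $x$. The homotopy $\alpha\circ p$ thus gives an element of $\Gamma$ whose logarithm is $\beta\otimes\delta_tz$ plus a term with values in $\LL_{2j}$. Composing $p$ with a reflection gives the opposite sign.

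\textsc{Step 2. A bounded geometric potential.}
We repeat the proof of Lemma~\ref{le:potential}, starting from a geometric potential. In \eqref{eq:split}, we use a spanning family $\beta_i\otimes\delta_tz_i$ from Step 1, with $\beta_i$ and $z_i$ independent of $t$. This family is bounded uniformly in $t\le1$. We may therefore absorb the fractional parts of the $\lambda_i$ into $\xi_j'$, and assume that $\lambda_i\in\Z$. The last two terms of \eqref{eq:split} are then removed by left multiplication by elements of $\Gamma$, without changing the lower components. We obtain a geometric potential $e^\xi$ of $\omega$ with $|e^\xi|\lesssim1$. Let $F$ and $a$ be the corresponding homotopy and potential.

\textsc{Step 3. Conclusion.}
Let $P=X\times I$ and $A=X\times\{0,1\}$. The $t$-connection $\Theta=\mu_t(e^{(1-s)\xi})$ satisfies $\|\Theta\|\lesssim1$ and $\|\Theta|_A\|_*\lesssim1$. It is obtained from $\delta_tF^*\eta$ by the gauge $a^{-1}e^{(1-s)\xi}$, which equals $1$ on $A$.

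If (E) holds, Theorem~\ref{th:sharp} gives a gauge $g$, equal to $1$ on $A$, with $\|\Theta^g\|_*\lesssim1$. We apply Lemma~\ref{le:shadow} to $F$ and $\delta_L(\Theta^g)$, with $\Lambda\lesssim L$. This gives a $CL$-Lipschitz nullhomotopy of $f$, and proves that (3) implies (1).

Without (E), we use Proposition~\ref{pr:loss} instead, and can take $\Lambda\le C_\eps L^{1+\eps}$. This proves the first part of Proposition~\ref{pr:gap}.

\subsection{Necessity of the conditions}
We use the following consequence of Lemma~\ref{le:shadow}.

\begin{lemma}\label{le:test}
Let $\omega$ be a $t$-connection on $\Sp^n$ which has a potential and satisfies $\|\omega\|_*\le B$. There is a nullhomotopic $CBL$-Lipschitz map $u\colon\Sp^n\to Y$ with the following property. If $u$ has an $ML$-Lipschitz extension to $\bB^{n+1}$, with $M\ge B$, then $\omega$ extends to a $t$-connection $\Theta$ on $\bB^{n+1}$ with $\|\Theta\|_*\lesssim M^{n+1}$.
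\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:shadow} to $\delta_L\omega$ and a constant map, with $\Lambda=BL$, and call the resulting map $u$. Place the homotopy from $\delta_L\omega$ to $u^*\eta$ on a collar. Fill the rest of the ball with the pullback of $\eta$ by the extension of $u$, and apply $\delta_t$.
\end{proof}

\textsc{Step 1. Condition \textup{(R)}.}
Suppose that (R) fails. By \eqref{eq:R}, the rank of $\partial^t\colon\LL_n\to\LL_{n-1}$ drops at $t=0$ for some $n\ge2$. Since $\partial^t-\partial^0=O(t)$, the smallest nonzero singular value of this map is $O(t)$. Hence there is a boundary $z_t\in\LL_{n-1}$ of norm $1$ such that $|w|\gtrsim L$ whenever $\partial^tw=z_t$.

The $t$-connection $v\otimes z_t$ on $\Sp^n$ has a potential. Proposition~\ref{pr:loss} gives a gauge $g$ with $|g|+\|(v\otimes z_t)^g\|_*\le B$, where $B\le C_\eps L^\eps$. Let $u$ be the $C_\eps L^{1+\eps}$-Lipschitz map which Lemma~\ref{le:test} associates with $(v\otimes z_t)^g$.

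Suppose that $u$ has an $ML$-Lipschitz extension, with $M\ge B$. Adding the homotopy defined by $g$ as a collar, we extend $v\otimes z_t$ to the ball with norm at most $M^C$. Lemma~\ref{le:class}(3) then gives $L\le M^{C_0}$, where $C_0$ does not depend on $\eps$. Take $\eps=1/(2C_0)$. For large $L$, every extension of $u$ has Lipschitz constant at least $L^{1+2\eps}$. This proves the second part of Proposition~\ref{pr:gap}. In particular, (2) implies (R).

\textsc{Step 2. Condition \textup{(E)}.}
Assume (2), and write $H^*=H^*(Y;\R)$. We prove by induction on $k$ that each nonzero class in $H^k$ has nonzero image under some graded algebra homomorphism $H^*\to\bigwedge^*\R^k$. Since $H^*$ is finite-dimensional, this implies (E). We use weak limits, as in \cite{BM}.

It suffices to show that the integrals $\int_{\bB^k}\rho$ of linear connections span $V_k$. Indeed, a nonzero class is then sent to a nonzero form by some homomorphism $H^*\to\Omega^*(\bB^k)$, and we evaluate the forms at a suitable point. If $w\in V_k$ and $\partial_1w=0$, then any $k$-form tensored with $w$ is a linear connection. This settles the case $k=2$, and allows us to work modulo $\ker\partial_1$.

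Let $k\ge3$ and $w\in V_k$. The subalgebra $\LL'\subset\LL$ generated by $V_2,\dotsc,V_{k-1}$ is the model of a finite complex with cohomology $H^*/H^{\ge k}$. This complex satisfies (E), by the induction hypothesis. The $t$-connection $v\otimes\partial^tw$ on $\Sp^{k-1}$ is bounded and has values in $\LL'$. By Theorem~\ref{th:sharp}, there is a gauge $g_t$ for $\LL'$ with $\|(v\otimes\partial^tw)^{g_t}\|_*\lesssim1$.

Viewed in $\LL$, this connection has a potential. By Lemma~\ref{le:test} and (2), it extends to a $t$-connection $\Theta_t$ on $\bB^k$ with $\|\Theta_t\|_*\lesssim1$. We add the homotopy defined by $g_t$ as a collar; this collar has no component in $V_k$. Applying Lemma~\ref{le:class}(3) and taking components of length two, we get
\[
\partial_1w=\pm\partial_1\int_{\bB^k}\Theta_t^{[1]} .
\]
As $t\to0$, the forms $\Theta_t^{[1]}$ stay bounded, while $\Theta_t^{[r]}=O(t)$ for $r\ge2$. A subsequence of $\Theta_t$ therefore converges weakly to a linear connection $\rho$, and $\int\rho=\pm w$ modulo $\ker\partial_1$. This completes the induction and the proof of Theorem~\ref{th:main}.\qed

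\subsection{A non-formal example}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
The space $Y$ has the cohomology ring of $Y_0=(\Sp^4\times\Sp^4)\vee\Sp^3\vee\Sp^3$. This ring embeds in $\bigwedge^*\R^8\oplus\bigwedge^*\R^3\oplus\bigwedge^*\R^3$, so (E) holds.

The Lie model has generators $a,b,c,d,e$ of degrees $3,3,2,2,7$. The first four are cycles, and
\[
\partial^te=[a,b]+t[c,[c,d]] .
\]
The cubic term gives a nonzero Massey product of the classes dual to $c,c,d$. It has no indeterminacy, since $H^5(Y)=0$. Hence $Y$ is not formal.

To check (R), grade $\LL$ by the number $\nu$ of occurrences of $e$. The differential $\partial^t$ lowers both $\nu$ and the degree by one. Thus $\LL$ splits into finite-dimensional subcomplexes, on each of which the degree minus $\nu$ is constant. The rational homotopy Lie algebra of a wedge is the free product of those of its summands. So $H(\LL,\partial^0)$ is generated by $a,b,c,d$, and it is concentrated in $\nu=0$. By semicontinuity, the same holds in each subcomplex for small $t>0$, and hence for all $t>0$. Comparing Euler characteristics, we see that the dimension of the homology does not depend on $t$. This is (R), and Theorem~\ref{th:main} applies.
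\end{proof}

\section{Proof of Theorem \ref{th:homotopies}}\label{s:homotopies}

Sufficiency is proved in \cite{CDMW}. For necessity, we generalize the mechanism of the example in \cite{CMW}. Suppose that $Y$ is not rationally a product of odd spheres. Since its cohomology is finite-dimensional, its Sullivan minimal model has nonzero differential.

\textsc{Step 1. An invariant.}
Let $n$ be the lowest degree of a generator with nonzero differential. This differential is a nonzero polynomial $p$ of degree $n+1$ in the generators $x_i$ of degrees $k_i\le n-1$. These generators are closed, and we scale them to be integral. They define a map $\varphi\colon Y\to\mathcal K=\prod K(\Z,k_i)$ with $\varphi^*p=0$. Its homotopy fiber has finite homotopy groups in degrees at most $n-1$.

Let $T=\T^n\times\Sp^1$, and let $T^\circ$ be $T$ minus an open ball. For $G\colon T^\circ\to Y$, the classes $G^*x_i$ extend uniquely to $T$, and we put
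\[
p(G)=\langle p(G^*x_1,G^*x_2,\dotsc),[T]\rangle .
\]
This number is an additive function of the class $[G|_{\partial T^\circ}]\in\pi_n(Y)$. Indeed, $p$ lifts to a class $\tilde p\in H^{n+1}(\mathcal K,Y;\Q)$. Since $\pi_n(\mathcal K)=\pi_{n+1}(\mathcal K)=0$, the map $\varphi\circ G$ extends over the missing ball, and $\pi_{n+1}(\mathcal K,Y)\cong\pi_n(Y)$. The number $p(G)$ is the value of $\tilde p$ on that ball.

\textsc{Step 2. A map with $p(G)\ne0$.}
Choose a monomial $x_{i_1}\dotsm x_{i_s}$ of $p$, and split the $n+1$ coordinates of $T$ into blocks of sizes $k_{i_1},\dotsc,k_{i_s}$. Send each $x_i$ to the sum of the volume classes of the blocks assigned to it. The chosen monomial has nonzero image, and all the others have image zero. We obtain a map $T\to\mathcal K$ on which $p$ does not vanish.

The space $T^\circ$ deformation retracts onto the $n$-skeleton of $T$. On this skeleton, the successive obstructions to a lift to $Y$ have finite coefficient groups. Multiplication by an integer $m$ on $T$ is cellular, and it multiplies cellular $j$-cochains by $m^j$. Precomposing with such maps kills the obstructions one at a time. This gives a map $G$ with $p(G)\ne0$. Let $\alpha\in\pi_n(Y)$ be its boundary class.

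\textsc{Step 3. The lower bound.}
Let $f_0$ be the restriction of $G$ to a slice $\T^n\times\{s\}$ which misses the ball. We may take $f_0$ Lipschitz, and constant on a small ball $D$. Let $f_N$ be obtained by inserting $N$ rescaled copies of $\alpha$ in $D$. It is $L$-Lipschitz with $L=CN^{1/n}$. Cutting $T^\circ$ along the slice shows that inserting $\alpha$ does not change the homotopy class of $f_0$. Hence $f_N$ is homotopic to $f_0$.

Let $F$ be a $\Lambda$-Lipschitz homotopy between them, with $\Lambda\ge1$. Gluing its two ends outside $D$, we obtain a map on $T^\circ$ with boundary class $\pm N\alpha$. Thus $|p(F)|=N|p(G)|$.

On the other hand, $F^*x_i=f_0^*x_i+c_i\,[\dd s]$ for some $c_i\in H^{k_i-1}(\T^n)$. Integrating over products of $\Sp^1$ with coordinate subtori which miss $D$, we get $|c_i|\lesssim\Lambda^{k_i}\le\Lambda^{n-1}$. Since $[\dd s]^2=0$, the number $p(F)$ is a fixed linear function of the $c_i$. Therefore $N\lesssim\Lambda^{n-1}$, that is, $\Lambda\gtrsim L^{n/(n-1)}$. So $Y$ does not have linear homotopies.\qed

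\appendix
\section{Explicit construction of the corrugation}\label{a:corr}

\begin{proof}[Proof of Lemma~\ref{le:corr}]
Let $N$ be a large integer.

\textsc{Step 1. A map of the plane.}
We construct a map $(x,s)\mapsto(x',s')$ for which the preimage of the horizontal axis is a steep zigzag. Put
\[
h(x)=N\operatorname{dist}(x,2\Z),\qquad u=s-h(x),\qquad
\sigma(x)=\operatorname{sign}(h'(x))\min\{1,N\operatorname{dist}(x,\Z)\}.
\]
We use four continuous piecewise affine functions.
\begin{itemize}
\item $\beta$ is odd and equals $u$ on $[0,1/N]$. It then decreases with slope $-1/N$ until it reaches $0$, and vanishes afterwards.
\item $\theta$ is the truncation to $[-1/N,1/N]$.
\item $\chi$ equals $j$ on $[j-3/N,j+3/N]$ for each $j\in\Z$, and is affine between these intervals.
\item $\lambda$ is odd and vanishes on $[0,N+1]$. It then has slope $1+1/N$ until it meets $s-N^{-3}$, which happens before $s=2N^2$, and equals $s-N^{-3}$ afterwards.
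\end{itemize}
For $|s|\le2N^2$, we define
\[
y=x+\frac{\sigma(x)\beta(u)}{N},\qquad x'=\chi(y),\qquad s'=\lambda(s)+\frac{\theta(u)}{N^2}.
\]
For $|s|=2N^2$, this gives $(\chi(x),s)$. We interpolate linearly to the identity on $2N^2\le|s|\le3N^2$, and use the identity beyond. The map preserves the slab $|s|\le3N^2$ and moves points by at most $2N$.

Almost everywhere,
\[
\partial_xy=1-|\sigma|\beta'(u)+\frac{\sigma'\beta(u)}{N},\qquad
|\partial_sy|\le\frac1N,\qquad
\Bigl|\nabla\frac{\theta(u)}{N^2}\Bigr|\le\frac2N .
\]
Hence the diagonal entries of the differential are at most $1+C/N$ in absolute value, and the other two are at most $C/N$. The map is thus $(1+C/N)$-Lipschitz.

The number $\lambda(s)$ is either zero or has the sign of $u$. Therefore $|s'|<N^{-3}$ forces $|u|<1/N$. On the open set $\{|u|<1/N\}$, we have $\lambda(s)=0$ and $\beta'(u)=1$. In this set, $\partial_xy=0$ where $\operatorname{dist}(x,\Z)>1/N$, and $\chi(y)$ is locally constant where $\operatorname{dist}(x,\Z)<2/N$. So the map is locally $C/N$-Lipschitz on the preimage of $\{|s'|<N^{-3}\}$.

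By rescaling, we obtain for each $b>0$ a $(1+C/N)$-Lipschitz map which is locally $C/N$-Lipschitz on the preimage of $\{|s'|<b\}$. It moves points by at most $N^6b$, preserves the slab $|s|\le N^6b$, and is the identity outside this slab.

\textsc{Step 2. The general case.}
Enumerate the $p=k(k-1)$ ordered pairs $(i,j)$ of distinct indices, so that pairs with the same $j$ are consecutive. Put $N=\lfloor R^{1/(7p)}\rfloor$ and $b_\nu=3N^{7(p-\nu)}$ for $1\le\nu\le p$.

For the $\nu$-th pair $(i,j)$, let $\phi_\nu$ act on $(x_i,x_j)$ by the map of Step 1 with $b=b_\nu$, translated to each level $x_j\in S$, and let it fix the other coordinates. The slabs are disjoint, since $2N^6b_1<R$. The composition $\psi=\phi_p\circ\dotsb\circ\phi_1$ is $(1+C/N)$-Lipschitz and moves points by at most $R$.

Suppose that the $j$-th coordinate of $\psi(x)$ is within distance $2$ of $S$. The maps applied after $\phi_\nu$ move points by at most $2b_\nu/N$ in total. So the $j$-th coordinate of $\phi_\nu\circ\dotsb\circ\phi_1(x)$ is at distance less than $b_\nu$ from $S$, for every $\nu$.

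Near the relevant point, the factor associated with $(i,j)$ is therefore the sum of a $C/N$-Lipschitz map and the coordinate projection which kills $e_i$ and $e_j$. These $k-1$ factors are consecutive, and the product of their projections is zero. Hence $\psi$ is $C/N$-Lipschitz near $x$. The lemma follows with $c=1/(8p)$.
\end{proof}

\end{document}
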